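\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmq}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Hh}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\fin}{f_{\mathrm{in}}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Eventual regularity for the Landau--Fermi--Dirac equation]{Eventual regularity and exponential relaxation for the inhomogeneous Landau--Fermi--Dirac equation with soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
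We consider the spatially inhomogeneous Landau--Fermi--Dirac equation in a bounded domain of $\R^3$ with Fermi--Dirac inflow, for all soft potentials $-3\le\gamma<0$, the Coulomb case included. From every datum of finite energy we construct a global weak solution which, after a time that does not depend on the datum, is smooth, stays away from saturation and has Gaussian tails. It converges to equilibrium exponentially fast, in entropy and pointwise. No bound on the hydrodynamic fields is assumed, and the quantum parameter need not be small. The result covers the range $-\frac13<\gamma<0$, where the energy is supercritical. The proof is a level set iteration in which the conservation laws remove the self-interaction of the fast particles, and the boundary removes these particles at an arbitrarily large rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
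This paper is about a gas of fermions in a container which exchanges particles with a reservoir. Let $\Omega\subset\R^3$ be a bounded open set with $C^2$ boundary and outward normal $\mathbf n$, and let $\Sigma_-=\{(x,v)\in\partial\Omega\times\R^3: v\cdot\mathbf n(x)<0\}$. The Landau--Fermi--Dirac (LFD) equation with inflow $M$ reads
\begin{equation}\label{LFD}
\partial_tf+v\cdot\nabla_xf=Q(f)\ \text{ in }(0,\infty)\times\Omega\times\R^3,\qquad f=M\ \text{ on }(0,\infty)\times\Sigma_-,\qquad f(0)=\fin ,
\end{equation}
where $0\le f\le1$ and, with $F=f(1-f)$ and a star denoting evaluation at $v_*$,
\[
Q(f)=\nabla_v\cdot\int_{\R^3}a(v-v_*)\big\{F_*\nabla f-F\,\nabla f_*\big\}\dd v_*,\qquad a(z)=|z|^{\gamma+2}\,\Pi(z),\quad \Pi(z)=\mathrm{Id}-\frac{z\otimes z}{|z|^2}.
\]
We assume $-3\le\gamma<0$ throughout. The equation with quantum parameter $\varepsilon>0$, in which $F=f(1-\varepsilon f)$, takes this form in the unknown $\varepsilon f$ and the variables $(t,x)/\varepsilon$. Since $\Omega$ and $M$ are arbitrary, every $\varepsilon>0$ is covered.

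For the spatially homogeneous equation with $-2<\gamma<0$, Alonso, Bagland, Desvillettes and Lods \cite{ABDL} showed that solutions move away from the saturation level and relax to equilibrium at an explicit rate, provided $\varepsilon$ lies below a threshold fixed by the datum. We ask the same questions for the inhomogeneous problem \eqref{LFD}. The local mass and energy are then no longer controlled, and Pauli's bound does not prevent them from concentrating. Indeed, the scaling
\[
f(t,x,v)\longmapsto f\big(R^{3+\gamma}t,\,R^{2+\gamma}x,\,v/R\big)
\]
preserves the equation and the bound $0\le f\le1$, and multiplies the energy by $R^{-1-3\gamma}$. When $\gamma>-\frac13$, a concentration at large velocities thus costs arbitrarily little energy. We do not exclude such concentrations. We prove that they stop after a finite time, as Leray \cite{Leray} did for the Navier--Stokes equations. The main points are the following.
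\begin{itemize}
\item The datum only has to obey Pauli's bound and to have finite energy. It may contain vacuum regions and saturated regions.
\item The time after which the solution is smooth is the same for all data.
\item The relaxation is exponential, although the potentials are soft, and it is not conditional on any a priori bound.
\end{itemize}

\subsection{Thermal equilibrium}
The reservoir is described by a Fermi--Dirac statistics
\[
M(v)=\frac1{1+e^{\beta|v|^2/2-\alpha}},\qquad \alpha\in\R,\quad\beta>0 .
\]
There is no restriction on $\alpha$ and $\beta$, so $M$ may be arbitrarily close to a saturated ball. With $h(r)=\log\frac r{1-r}$, the relative entropy is
\[
\Hh(f)=\int_\Omega\int_{\R^3}\Phi(v,f)\dd v\dd x,\qquad \Phi(v,f)=\int_{M(v)}^f\big(h(r)-h(M(v))\big)\dd r .
\]
It is finite exactly when $f$ has finite energy (Lemma \ref{lem:ent}).

\subsection{Notations}
We write $\lv=(1+|v|^2)^{1/2}$, $\T=\partial_t+v\cdot\nabla_x$, and $B_R$ for the centred ball of radius $R$. The operators $\nabla$, $\dv$, $D^2$ and $*$ act in $v$. We set
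\[
A[g]=a*g,\qquad b[g]=(\dv a)*g,\qquad A=A[F],\qquad b=b[f],\qquad J=A\nabla f-bF,
\]
so that $Q(f)=\dv J$ and $\dv A=b[F]$. We also use
\[
p=f-M,\qquad u=h(f)-h(M),\qquad w=\lv^{-8},\qquad \sigma=\max(1,2+\gamma)\in[1,2).
\]
A collision invariant is a linear combination of $1,v_1,v_2,v_3,|v|^2$. Unless stated otherwise, the constants $C,c$, the large exponent $N$, the small exponent $\vartheta$ and the constants implicit in $\lesssim$ depend only on $\gamma,\Omega,\alpha,\beta$, and may change from line to line. A double integral without differentials is taken over $\Omega\times\R^3$.

\subsection{Weak solutions}
\begin{defi}\label{def:weak}
Let $0\le\fin\le1$ with $\iint\lv^2\fin<\infty$. A weak solution to \eqref{LFD} is a function $0\le f\le1$, weakly continuous in time, with $\sup_t\iint\lv^2f(t)<\infty$, such that:
\begin{enumerate}
\item for all $\psi\in C_c^\infty([0,\infty)\times\Omega\times\R^3)$,
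\[
\iint\fin\psi(0)+\int_0^\infty\!\!\iint\Big(f\,\T\psi+fA[F]:D^2\psi+\big(f\,b[F]+F\,b[f]\big)\cdot\nabla\psi\Big)\dd t=0;
\]
\item for all nonnegative $\varphi\in C_c^\infty((0,\infty)\times\R^3\times\R^3)$ whose support meets $(0,\infty)\times\partial\Omega\times\R^3$ only in $(0,\infty)\times\Sigma_-$,
\[
\lim_{\delta\to0}\frac1\delta\int_0^\infty\!\!\iint\ind_{\{\operatorname{dist}(x,\partial\Omega)<\delta\}}\,|f-M|\,\varphi\dd t=0 .
\]
\end{enumerate}
\end{defi}

We obtain solutions by vanishing viscosity, as in \cite{BLN}. For an integer $n\ge2$ let $\nu=n^{-2}$ and $\mathcal O_n=\Omega\times B_n$, and consider
\begin{equation}\label{app}
\T f-\nu\Delta_xf=Q(f)\ \text{ in }\mathcal O_n,\qquad f=M\ \text{ outside }\mathcal O_n,\qquad f(0)=M+\big(1-\tfrac1n\big)(\fin-M)\ind_{\mathcal O_n}.
\end{equation}
In Appendix \ref{app:cauchy} we show that \eqref{app} has a global solution such that, for every $T>0$,
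\[
p\in L^2\big(0,T;H^1_0(\mathcal O_n)\big),\qquad \partial_tp\in L^2\big(0,T;H^{-1}(\mathcal O_n)\big),
\]
and $f$ is bounded away from $0$ and $1$ on $[0,T]\times\mathcal O_n$. We call it a \emph{regularized solution}. It can be tested against Lipschitz functions of $(t,x,v,f)$ which vanish at $f=M$, and the usual chain rule applies. By convexity, $\Hh(f(0))\le\Hh(\fin)$.

\subsection{Main results}
\begin{theo}\label{theo:main}
Let $-3\le\gamma<0$. There are positive constants $T_\star,C,N,\omega,\kappa_\star$, depending only on $\gamma$, $\Omega$ and $M$, with the following property. For every measurable $\fin$ with $0\le\fin\le1$ and $\iint\lv^2\fin<\infty$, problem \eqref{LFD} has a global weak solution $f$ which satisfies:
\begin{enumerate}
\item \textbf{Exponential relaxation.} For all $t>0$,
\begin{equation}\label{eq:decay}
\Hh(f(t))\le Ce^{-\omega t}\min\big\{\Hh(\fin),\,t^{-N}\big\}.
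\end{equation}
\item \textbf{No saturation and Gaussian tails.} For $t>T_\star$ and $(x,v)\in\Omega\times\R^3$,
\begin{equation}\label{eq:point}
f(t,x,v)\le1-\kappa_\star,\qquad |f(t,x,v)-M(v)|\le Ce^{-\omega t-\omega|v|^2}.
\end{equation}
\item \textbf{Eventual regularity.} $f\in C^\infty((T_\star,\infty)\times\Omega\times\R^3)$, and the equation holds there in the classical sense.
\end{enumerate}
\end{theo}

Let us compare this with earlier work. The homogeneous LFD equation is studied in \cite{bag,ABL} for hard potentials, in \cite{ABDL} for moderately soft ones and in \cite{GGZ} for the Coulomb potential. For the inhomogeneous equation with large data we know of two results.
\begin{itemize}
\item Sampaio \cite{Sampaio} constructs weak solutions in the whole space for the Coulomb potential and uniformly non-saturated data. For general data and $\gamma<-2$, he solves a modified equation in which collisions are switched off on a saturated set.
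\item Golding and Henderson \cite{GH} construct global smooth solutions on the torus for the Coulomb potential and rapidly decaying, locally non-degenerate data. Their estimate of the tails is specific to $\gamma=-3$ and grows exponentially in time. They list bounded domains, other values of $\gamma$, and the long-time behaviour as open questions.
\end{itemize}
Theorem \ref{theo:main} bears on these three questions. For the classical Landau equation, the large-data theories of smoothness \cite{HS} and of relaxation \cite{DV} assume a priori bounds, the results of \cite{DD,CM} in domains concern perturbations of a Maxwellian, and implosions occur for $\gamma>\sqrt3$ \cite{BCG}.

Theorem \ref{theo:main} rests on two estimates which are uniform in $n$. The first is that regularized solutions satisfy \eqref{eq:decay}. The second turns smallness in the energy space into a pointwise bound, without any hypothesis on the coefficients.

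\begin{theo}\label{theo:eps}
There are $\kappa_0,c,N>0$ such that, for every regularized solution, every $t_0\ge0$ and every $\kappa\in(0,\kappa_0]$,
\[
\int_{t_0}^\infty\!\!\iint\lv^2|f-M|\dd t\le c\,\kappa^N\quad\Longrightarrow\quad |f-M|\le\kappa\lv^{-8}\ \text{ a.e.\ for }t\ge t_0+\kappa .
\]
\end{theo}

The proof follows the energy of the \emph{excess}, that is, of the part of $|f-M|$ lying above a level $s\lv^{-8}$. It uses three observations.
\begin{enumerate}
\item[(a)] At points $(t,x)$ where the excess is small, the coefficients are bounded. At the other points, the conservation laws let us replace the truncation by its complement, which vanishes where $f$ is large. In both cases the collision term is \emph{linear} in the excess.
\item[(b)] The weight $|v-\lambda x|^2$ is a collision invariant, and it decreases along fast trajectories at the rate $\lambda|v|^2$. It damps the energy of the excess at any prescribed rate, at the cost of a moment of order $\sigma<2$.
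\item[(c)] This lower moment is superlinearly small, by velocity averaging.
\end{enumerate}
Level set iterations were applied to the LFD equation in \cite{ABDL}, and combined with velocity averaging in \cite{GIMV}. Deng and Duan \cite{DD} used weights built on $x\cdot v$ to obtain exponential decay for soft potentials with inflow, near equilibrium. What is new here is (a), together with a weight which is an exact collision invariant. This makes the escape through the boundary usable for large solutions.

\begin{rmq}
Here is what Theorem \ref{theo:main} does not say. It concerns the limits of \eqref{app}, and we do not prove uniqueness of weak solutions. It gives no smoothness before $T_\star$, or up to $\partial\Omega$. The constants depend on the quantum parameter. The inequality $\sigma<2$ is essential, so the case $\gamma\ge0$ is left open. Finally, the statement has no analogue for general data on the torus, where a saturated ball is a discontinuous stationary solution.
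\end{rmq}

\subsection{Organization of the paper}
Section \ref{sec:pre} gathers the tools. Section \ref{sec:mom} establishes (a) and (b), and deduces a bound on the entropy which does not depend on the datum. Theorem \ref{theo:eps} is proved in Section \ref{sec:DG} and the exponential decay in Section \ref{sec:long}. Section \ref{sec:gauss} produces Gaussian tails and concludes. Appendix \ref{app:reg} contains the regularity bootstrap, and Appendix \ref{app:cauchy} the construction of solutions. In Sections \ref{sec:pre}--\ref{sec:gauss}, $f$ denotes a regularized solution, and no constant depends on $n$ or $\fin$.

\section{Preliminary results}\label{sec:pre}

\subsection{General estimates}
One has $\dv a=-2|z|^\gamma z$, while $\dv\dv a$ equals $-2(\gamma+3)|z|^\gamma$ if $\gamma>-3$ and $-8\pi\delta_0$ if $\gamma=-3$. Each of the kernels $a$, $\dv a$, $\dv\dv a$ is therefore the sum of a finite measure and of a function bounded by a multiple of $\langle z\rangle^\sigma$, $\langle z\rangle^{\sigma-1}$, $1$ respectively. Since $0\le F\le f\le1$,
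\begin{equation}\label{eq:coef}
|A|\lesssim m\lv^\sigma,\qquad|b|+|\dv A|\lesssim m\lv^{\sigma-1},\qquad|\dv b|\lesssim m,\qquad\text{where } m(t,x)=1+\int\lv^\sigma f\dd v .
\end{equation}

\begin{lem}\label{lem:ell}
There is $c_1>0$ such that $A\ge c\lv^{-3}\,\mathrm{Id}$ at every $(t,x)$ where $\int_{B_1}|p|\dd v\le c_1$.
\end{lem}
\begin{proof}
Since $|F-M(1-M)|\le|p|$, we have $\int_{B_1}F\ge c$ if $c_1$ is small. For a unit vector $e$,
\[
Ae\cdot e=\int F_*|v-v_*|^\gamma\,|(v-v_*)\times e|^2\dd v_*,
\]
and $|(v-v_*)\times e|$ is the distance from $v_*$ to the line $v+\R e$. The points of $B_1$ within distance $r$ of a line have measure $O(r^2)$. For a fixed small $r$, the remaining points carry half of $\int_{B_1}F$, and there $|v-v_*|^\gamma\gtrsim\lv^{-3}$.
\end{proof}

We fix once and for all $\kappa_0\in(0,1)$ such that
\begin{equation}\label{eq:k0}
2\kappa_0\le\min\Big\{\frac{c_1}{|B_1|},\ 1-M(0),\ \inf_{B_1}M\Big\}.
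\end{equation}

\subsection{Entropy and entropy production}
Because $a(z)z=0$ and $\nabla h(M)=-\beta v$, the flux can be written as
\begin{equation}\label{eq:J}
J=F\int F_*\,a(v-v_*)(\nabla u-\nabla u_*)\dd v_*=F(A\nabla u-W),\qquad W=b[p]+\beta A\big[F-M(1-M)\big]v .
\end{equation}
Symmetrization gives $\int J\cdot\nabla\psi\dd v=0$ for every collision invariant $\psi$, and
\[
D(t,x):=\int J\cdot\nabla u\dd v=\frac12\int\!\!\int FF_*\,a(v-v_*)(\nabla u-\nabla u_*)\cdot(\nabla u-\nabla u_*)\dd v\dd v_* .
\]
By the Cauchy--Schwarz inequality, for every vector field $X$,
\begin{equation}\label{eq:CS}
\Big|\int J\cdot X\dd v\Big|\le\sqrt{2D}\,\Big(\int FAX\cdot X\dd v\Big)^{1/2}.
\end{equation}
Write $\Hh(t)=\Hh(f(t))$. Testing \eqref{app} with $u$ gives
\begin{equation}\label{eq:H}
\frac{\mathrm d}{\mathrm dt}\Hh+\int_\Omega D\dd x+\nu\iint\frac{|\nabla_xf|^2}F=0 .
\end{equation}

We shall need a version of $\Phi$ with bounded slope. Let $k(v)=\beta\lv^2/4$ and define $f^\pm(v)$ by $h(f^\pm)=h(M)\pm k$. Then $f^+\lesssim e^{-\beta|v|^2/4}$ and $f^+\le1-c$. Set
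\[
\xi=\xi(v,f)=\max\big(-1,\min(u/k,1)\big),\qquad\Gamma=\int_M^f\xi(v,r)\dd r,\qquad\tilde p=\max\big(f^-,\min(f,f^+)\big)-M,
\]
and let $E(t,x)=\int\Phi\dd v$ be the local entropy.

\begin{lem}\label{lem:ent}
One has
\begin{equation}\label{eq:ent1}
2p^2\le\Phi,\qquad k\Gamma\le\Phi\lesssim k\Gamma\le k|p|,\qquad kF\xi^2\lesssim\Phi ,
\end{equation}
and, for every $j\ge0$ and with a constant depending on $j$ in the first inequality,
\begin{equation}\label{eq:ent2}
\|\lv^j\tilde p\|_{L^1_v}+\|\lv^j\tilde p\|_{L^2_v}\lesssim\min(1,\sqrt E),\qquad\int\lv^2|p|\dd v\lesssim\sqrt E+E .
\end{equation}
In particular $m\lesssim1+E$.
\end{lem}
\begin{proof}
Since $\partial_f^2\Phi=1/F$, we have $\Phi\ge2p^2$ and $\Phi\ge p^2/(2(f+M))$. The bounds $k\Gamma\le\Phi$ and $\Gamma\le|p|$ are immediate, and $\Phi=k\Gamma$ when $f^-\le f\le f^+$.

If $f>f^+$, the mean of $h-h(M)$ over $[f^+,f]$ is at most $1-\log(1-f^+)-h(M)\lesssim k$. If $f<f^-$, the mean of $h(M)-h$ over $[f,f^-]$ is at most $h(M)+1-\log f^-\lesssim k$. As $|\xi|=1$ on these intervals, $\Phi\lesssim k\Gamma$ follows.

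Next, $\mathrm df/\mathrm du=F$ and $|\mathrm d\log F/\mathrm du|\le1$. Hence
\[
\Phi\ge F\int_0^{|u|}r\,e^{r-|u|}\dd r\gtrsim F\min(u^2,|u|)\gtrsim F\min(u^2/k,k)=kF\xi^2 .
\]
Finally, $\Phi(v,f)\ge\Phi(v,M+\tilde p)$ gives $\tilde p^2\lesssim e^{-\beta|v|^2/4}\Phi$, and also $|\tilde p|\lesssim e^{-\beta|v|^2/4}$. This proves the first part of \eqref{eq:ent2}. The second follows from $|p-\tilde p|\le\Gamma\le\Phi/k$.
\end{proof}

\subsection{An averaging lemma}
We use the following quantitative form of velocity averaging. Its proof is the standard interpolation argument, see for instance \cite{LPT}. Let $P_j$ be the Littlewood--Paley projection onto spatial frequencies $\lesssim2^j$.

\begin{lem}\label{lem:avg}
Let $R\ge1$, $\nu\ge0$, and let $0\le z\le1$ vanish for $t<0$ and solve
\[
(\T-\nu\Delta_x)z=\sum_{|i|\le2}\partial_v^i\mu_i\ \text{ in }\R\times\R^3\times B_R,\qquad\|z\|_{L^1}+\sum_i\|\mu_i\|_{L^1}\le\mathcal E .
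\]
Let $\bar z=\int z\varphi\dd v$, where $\varphi\in C^2_c(B_R)$ and $\|\varphi\|_{C^2}\le1$. Then, for every integer $j_0\ge0$,
\begin{equation}\label{eq:avg1}
\bar z=P_{j_0}\bar z+r_1+r_2,\qquad\|r_1\|_{L^1}+\|r_2\|_{L^2}^2\lesssim R^22^{-j_0/4}\mathcal E .
\end{equation}
If moreover $\sup_t\|z(t)\|_{L^1}\le\mathcal E$, then for $0<\epsilon\le1$,
\begin{equation}\label{eq:avg2}
\big|\{(t,x):\bar z>\epsilon\}\big|\lesssim R^2\epsilon^{-3}\mathcal E^{13/12}.
\end{equation}
\end{lem}
\begin{proof}
To estimate $(P_j-P_{j-1})\bar z$, take $\Lambda=2^{3j/4}$ and write
\[
z=\int_0^\infty e^{-\Lambda s}e^{\nu s\Delta_x}\Big(\Lambda z+\sum_i\partial_v^i\mu_i\Big)(t-s,x-sv,v)\dd s .
\]
In the Fourier variables $(\tau,\eta)$ of $(t,x)$, the first term is $\Lambda\hat z/(\Lambda+\nu|\eta|^2+\mathrm i(\tau+v\cdot\eta))$. For $|\eta|\sim2^j$,
\[
\int_{B_R}\frac{\Lambda^2\dd v}{\Lambda^2+(\tau+v\cdot\eta)^2}\lesssim R^2\Lambda2^{-j}.
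\]
Since $z^2\le z$, this term contributes a function of squared $L^2$ norm $\lesssim R^22^{-j/4}\mathcal E$.

In the second term, each derivative $\partial_v$ becomes $\partial_v+s\partial_x$ acting on the shifted function. After integration by parts against $\varphi$, its contribution has $L^1$ norm at most
\[
C\mathcal E\int_0^\infty e^{-\Lambda s}(1+2^js)^2\dd s\lesssim2^{2j}\Lambda^{-3}\mathcal E=2^{-j/4}\mathcal E .
\]
Summing over $j>j_0$ gives \eqref{eq:avg1}.

If $\mathcal E\ge c\epsilon$, \eqref{eq:avg2} follows from Chebyshev's inequality. Otherwise choose $j_0$ with $2^{3j_0}\sim c\epsilon/\mathcal E$. Then $|P_{j_0}\bar z|\le C2^{3j_0}\mathcal E\le\epsilon/2$, and Chebyshev's inequality for $r_1$ and $r_2$ gives \eqref{eq:avg2}.
\end{proof}

\section{Moment estimates}\label{sec:mom}

\subsection{The equation for the excess}
Let $s,d>0$ with $s+d\le1$. Define
\[
\Theta(r)=\operatorname{sgn}(r)\min\Big(\frac{(|r|-s)_+}d,1\Big),\qquad Z(r)=\int_0^r\Theta,
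\]
and
\[
y=\frac pw,\qquad\theta=\Theta(y),\qquad\zeta=wZ(y),\qquad S_s=\{|p|>sw\}.
\]
Thus $\partial_f\zeta=\theta$, and
\begin{equation}\label{eq:zeta}
\big(|p|-(s+d)w\big)_+\le\zeta\le|p|\ind_{S_s},\qquad\zeta\ge\tfrac12d\,w\,\theta^2 .
\end{equation}
The constants in the next two results do not depend on $s$ and $d$.

\begin{lem}\label{lem:kato}
In the sense of distributions on $(0,\infty)\times\R^3\times\R^3$,
\begin{equation}\label{eq:kato}
(\T-\nu\Delta_x)\zeta+\mu=D^2:(A\zeta)+\dv G_1+G_0,\qquad\mu=\Theta'(y)\Big(wA\nabla y\cdot\nabla y+\frac\nu w|\nabla_xf|^2\Big)\ge0,
\end{equation}
where
\begin{equation}\label{eq:G}
|G_0|\lesssim m\,w\,\ind_{S_s},\qquad|G_1|\lesssim m\lv^{\sigma-1}(|p|+w)\ind_{S_s}.
\end{equation}
Moreover, if $\psi$ is a collision invariant, then $I[\psi]=\int(\zeta A:D^2\psi-G_1\cdot\nabla\psi+G_0\psi)\dd v$ satisfies
\begin{equation}\label{eq:hot}
|I[\psi]|\lesssim m\int w\big(\lv^\sigma|D^2\psi|+\lv^{\sigma-1}|\nabla\psi|+|\psi|\big)\dd v .
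\end{equation}
\end{lem}
\begin{proof}
The product of $\theta$ and any smooth function is an admissible test function in \eqref{app}. Hence, in the whole space,
\[
(\T-\nu\Delta_x)\zeta+\frac\nu w\Theta'(y)|\nabla_xf|^2=\dv(\theta J)-\Theta'(y)J\cdot\nabla y .
\]
Since $f=M+wy$, we have $J=wA\nabla y+K(v,y)$, where
\[
K(v,r)=A(\nabla M+r\nabla w)-(M+rw)(1-M-rw)\,b .
\]
The derivatives of order $j\le2$ of $M$ and $w$ are $O(w\lv^{-j})$. By \eqref{eq:coef}, for fixed $|r|\le1$,
\[
|K(v,r)|\lesssim m\lv^{\sigma-1}w,\qquad|\dv K(v,r)|\lesssim mw .
\]
Put $\mathcal K=\int_0^y\Theta'(r)K(v,r)\dd r$ and $G_0=\int_0^y\Theta'(r)\dv K(v,r)\dd r$. Then
\[
\Theta'(y)K(v,y)\cdot\nabla y=\dv\mathcal K-G_0,\qquad|\mathcal K|\lesssim m\lv^{\sigma-1}w\ind_{S_s},\qquad |G_0|\lesssim mw\ind_{S_s}.
\]
On the other hand, $\theta J=wA\nabla Z(y)+\theta K(v,y)$, that is,
\begin{equation}\label{eq:thetaJ}
\theta J=\dv(A\zeta)+G,\qquad G=-\zeta\dv A+\big(y\theta-Z(y)\big)A\nabla w+\theta A\nabla M-\theta Fb .
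\end{equation}
As $|y\theta-Z(y)|\le\ind_{S_s}$ and $F\lesssim|p|+w$, we get \eqref{eq:kato} and \eqref{eq:G} with $G_1=G-\mathcal K$.

Now let $\psi$ be a collision invariant. The terms of $I[\psi]$ containing $\mathcal K$ and $G_0$ obey \eqref{eq:hot}. The remaining terms add up to
\[
-\int\theta J\cdot\nabla\psi\dd v=-\int(\theta-1)J\cdot\nabla\psi\dd v .
\]
Identity \eqref{eq:thetaJ} remains true when $\theta,Z(y),\zeta$ are replaced by $\theta-1$, $Z(y)-y$, $\zeta-p$, and this leaves $y\theta-Z(y)$ unchanged. We have $|\zeta-p|\le w$ where $p\ge0$, and $|\zeta-p|\le2M\lesssim w$ where $p<0$. Also $F\le M+w\lesssim w$ wherever $\theta\ne1$. So the new $G$ is $O(m\lv^{\sigma-1}w)$, and \eqref{eq:hot} follows.
\end{proof}

\subsection{Escape of the fast particles}
For $\lambda\ge1$ let $\psi_\lambda=|v-\lambda x|^2+\lambda^2$. Since $\Omega$ is bounded, $\lv^2\lesssim\psi_\lambda\le2|v|^2+C\lambda^2$.

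\begin{prop}\label{prop:escape}
For all $\lambda\ge1$,
\begin{equation}\label{eq:escape}
\frac{\mathrm d}{\mathrm dt}\iint\zeta\psi_\lambda+\lambda\iint|v|^2\zeta+\iint\mu\le C\iint\big(\lv^2+\lambda^3\lv^\sigma\big)(|p|+w)\ind_{S_s}.
\end{equation}
\end{prop}
\begin{proof}
We test \eqref{eq:kato} with $\psi_\lambda\ge1$, which is a collision invariant for each $x$. One has
\[
v\cdot\nabla_x\psi_\lambda+\nu\Delta_x\psi_\lambda=-2\lambda|v|^2+2\lambda^2x\cdot v+6\nu\lambda^2\le-\lambda|v|^2+C\lambda^3 .
\]
It remains to bound $I[\psi_\lambda]$. Set
\begin{equation}\label{eq:Y}
Y(t,x)=\int\lv^\sigma|p|\ind_{S_s}\dd v,\qquad\text{so that}\quad m\lesssim1+Y .
\end{equation}
Where $Y\ge1$, \eqref{eq:hot} gives $|I[\psi_\lambda]|\lesssim\lambda^2Y$. Where $Y<1$, we have $m\lesssim1$, and \eqref{eq:coef} and \eqref{eq:G} give
\[
|I[\psi_\lambda]|\lesssim\int\big(\lv^2+\lambda^2\lv^\sigma\big)(|p|+w)\ind_{S_s}\dd v .\qedhere
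\]
\end{proof}

\subsection{A bound independent of the datum}
\begin{prop}\label{prop:univ}
$\Hh(t)\le Ct^{-N}$ for $0<t\le1$.
\end{prop}
\begin{proof}
Take $s=d=\frac12$ and $\mathcal Y(t)=\iint\zeta\psi_\lambda$. Then $|p|\le\zeta+w$, and Lemma \ref{lem:ent} gives $\Hh\lesssim\mathcal Y+1$ and $\mathcal Y\lesssim\lambda^2(\Hh+1)$. Since $\sigma<2$, there are $\lambda_0$ and $N$ such that, with the constant of \eqref{eq:escape},
\[
C\big(\lv^2+\lambda^3\lv^\sigma\big)+\tfrac18\lambda\psi_\lambda\le\lambda|v|^2\qquad\text{for }\lambda\ge\lambda_0,\ |v|\ge\lambda^N .
\]
For the other velocities we use $\zeta\le1$. With a larger $N$, now fixed, this gives $\mathcal Y'+\lambda\mathcal Y/8\le C\lambda^N$. After enlarging $\lambda_0$, we get for all $t\ge0$ and $\lambda\ge\lambda_0$,
\[
\Hh(t+\lambda^{-1/2})\le C\lambda^2e^{-\sqrt\lambda/8}\,\Hh(t)+C\lambda^N\le2^{-N-1}\Hh(t)+C\lambda^N .
\]
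Apply this with the parameter $2^j\lambda$ between the times $t_{j+1}$ and $t_j$, where $t_j=\sum_{i\ge j}(2^i\lambda)^{-1/2}$. As $\Hh(t_j)\le\Hh(0)<\infty$, iteration yields
\[
\Hh(t_0)\le C\sum_{j\ge0}2^{-(N+1)j}(2^j\lambda)^N=2C\lambda^N .
\]
Since $t_0$ is a fixed multiple of $\lambda^{-1/2}$ and $\Hh$ is nonincreasing, the result follows.
\end{proof}

\section{Pointwise bounds by De Giorgi's method}\label{sec:DG}

Fix $t_0\ge0$ with $\int_{t_0}^\infty\iint\lv^2|p|\dd t\le1$. For $0<s\le1$ set
\[
U(s)=\int_{t_0+s}^\infty\iint\lv^2|p|\ind_{S_s}\dd t,\qquad V(s)=\int_{t_0+s}^\infty\iint\lv^\sigma|p|\ind_{S_s}\dd t .
\]
Both are nonincreasing, and $V\le U\le1$. Let $0<d\le s$ with $s+2d\le\kappa_0$. Let $\chi(t)$ increase from $0$ at $t_0+s$ to $1$ at $t_0+s+d$, with $\chi'\lesssim1/d$, and put $z=\chi\zeta$. On $S_s$ we have $w\le|p|/d$. Multiplying \eqref{eq:escape} by $\chi$ and integrating in time gives
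\begin{equation}\label{eq:energy}
\sup_t\iint z+\lambda\int\!\!\iint|v|^2z\dd t+\int\!\!\iint\chi\mu\dd t\lesssim d^{-1}\big(U(s)+\lambda^3V(s)\big),\qquad\lambda\ge1 .
\end{equation}

\begin{lem}\label{lem:U}
$U(s+2d)\lesssim d^{-2}U(s)^{2/3}V(s)^{1/3}$.
\end{lem}
\begin{proof}
By \eqref{eq:zeta}, $\zeta\ge d|p|$ on $S_{s+2d}$. Since $\int\!\iint z\dd t\le V(s)$, \eqref{eq:energy} gives
\[
U(s+2d)\lesssim d^{-2}\big(\lambda^{-1}U(s)+\lambda^2V(s)\big).
\]
Choose $\lambda=(U(s)/V(s))^{1/3}\ge1$. If $V(s)=0$, then $U(s)=0$ and there is nothing to prove.
\end{proof}

\begin{lem}\label{lem:V}
There are $\vartheta,N>0$ such that $V(s+d)\lesssim d^{-N}U(s)^{1+\vartheta}$.
\end{lem}
\begin{proof}
Write $U=U(s)$, and assume $U>0$. For $R\ge1$ let $\mathcal A=S_{s+d}\cap\{t>t_0+s+d,\ |v|\le R\}$. Since $|p|\le1$,
\begin{equation}\label{eq:Vsplit}
V(s+d)\lesssim R^{\sigma-2}U+R^2|\mathcal A| .
\end{equation}
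On $\mathcal A$ we have $\chi=\theta^2=1$. By \eqref{eq:kato},
\[
(\T-\nu\Delta_x)z=\chi'\zeta-\chi\mu+\chi G_0+\dv(\chi G_1)+D^2:(Az).
\]
With $Y$ as in \eqref{eq:Y}, the integral of $|A|\zeta+|G_1|+|G_0|$ over $B_{2R}$ is $\lesssim Y/d$ where $Y<1$, and $\lesssim R^5m\lesssim R^5Y$ where $Y\ge1$. Together with \eqref{eq:energy} for $\lambda=1$, this shows that Lemma \ref{lem:avg} applies to $z$ on $B_{2R}$ with $\mathcal E\lesssim R^5U/d$.

Let $\rho_r$ be a standard mollifier supported in $B_r$, where $0<r\le1$. We cover $\mathcal A$ by three sets.

\smallskip\noindent\emph{The part where $\int_{B_1}|p|\dd v>c_1$.} As $|p|\le\zeta+\kappa_0$, \eqref{eq:k0} gives $\int_{B_1}z\dd v\ge c_1/2$ there. By \eqref{eq:avg2} with a fixed test function, this part has measure $\lesssim(R/d)^NU^{13/12}$.

\smallskip\noindent\emph{The part where $\int_{B_1}|p|\dd v\le c_1$ and $\theta^2*\rho_r\le\frac12$.} At such $(t,x)$, Lemma \ref{lem:ell} gives $\mu\gtrsim dR^{-11}|\nabla\theta|^2$ on $B_{2R}$, so that
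\[
\int_{B_R}|\theta^2-\theta^2*\rho_r|^2\dd v\lesssim r^2\int_{B_{2R}}|\nabla\theta|^2\dd v\lesssim r^2R^{11}d^{-1}\int\mu\dd v .
\]
By \eqref{eq:energy}, this part has measure $\lesssim r^2R^{11}d^{-2}U$.

\smallskip\noindent\emph{The part where $\theta^2*\rho_r>\frac12$.} By \eqref{eq:zeta}, $z*\rho_r\gtrsim dR^{-8}$ there. For each $v\in B_R$, apply \eqref{eq:avg2} with $\varphi=cr^5\rho_r(v-\cdot)$. This part has measure $\lesssim(R/(rd))^NU^{13/12}$.

\smallskip
Altogether, for some $N\ge2$,
\[
|\mathcal A|\lesssim(R/d)^N\big(r^2U+r^{-N}U^{13/12}\big).
\]
The choice $r=U^{1/(24N)}$ gives $|\mathcal A|\lesssim(R/d)^NU^{1+1/(12N)}$. Insert this in \eqref{eq:Vsplit} with $R=U^{-1/(24N(N+2))}$. The lemma follows because $\sigma<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:eps}]
Lemma \ref{lem:U} at the level $s+d$ and Lemma \ref{lem:V} give, with new exponents,
\[
U(s+3d)\le Cd^{-N}U(s)^{1+\vartheta}\qquad\text{for }0<d\le s,\ s+3d\le\kappa_0 .
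\]
For $U_j=U\big(\kappa(1-2^{-j-1})\big)$ this reads $U_{j+1}\le C\kappa^{-N}2^{Nj}U_j^{1+\vartheta}$. If $U_0\le c\kappa^{N/\vartheta}$ with $c$ small, induction gives $U_j\le2^{-Nj/\vartheta}U_0$. Hence $U(\kappa)=0$, which is the claim.
\end{proof}

\section{Long-time behaviour: exponential decay of the entropy}\label{sec:long}

We modify the entropy by the term $(x\cdot v)\Gamma$. It plays the role of $\psi_\lambda$, but it is quadratic near equilibrium. The next two lemmas hold at almost every $(t,x)$, and their integrals are taken in $v$.

\begin{lem}\label{lem:garding}
$\displaystyle\mathcal G:=\int kFA\nabla\xi\cdot\nabla\xi\lesssim D+E$.
\end{lem}
\begin{proof}
On $\{|u|<k\}$ we have $k\nabla\xi=\nabla u-\xi\nabla k$, and $\nabla\xi=0$ a.e.\ elsewhere. By \eqref{eq:J},
\[
\mathcal G=\int J\cdot\nabla\xi-\int\xi FA\nabla k\cdot\nabla\xi+\int FW\cdot\nabla\xi .
\]
The first term is $\lesssim\sqrt{D\mathcal G}$ by \eqref{eq:CS}.

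Since $|\nabla k|^2\lesssim k$, the second term is at most $C\sqrt{\mathcal G}\,\big(\int_{|u|<k}F\xi^2|A|\big)^{1/2}$. The last integral is $\lesssim E$. If $E\le1$, this follows from $|A|\lesssim k$ and \eqref{eq:ent1}. If $E>1$, it follows from $F\le f^+$ and $m\lesssim E$.

For the third term, let $f_r(v)=h^{-1}(h(M)+rk)$ and $F_r=f_r(1-f_r)$ for $|r|\le1$. Then $\tilde p/k=\int_0^\xi F_r\dd r$ and $|\nabla F_r|\lesssim\lv F_r$. Consequently
\[
\big|F\nabla\xi-\nabla(\tilde p/k)\big|\lesssim\lv|\tilde p|,\qquad\Big|\int FW\cdot\nabla\xi\Big|\lesssim\int\big(|\dv W|+\lv|W|\big)|\tilde p| .
\]
By \eqref{eq:J} and the description of the kernels in Section \ref{sec:pre}, there is a finite measure $\varpi$ such that
\[
|W|+|\dv W|\lesssim\lv^3\big(\varpi*|p|+\|\lv^2p\|_{L^1_v}\big).
\]
Since $\|p\|_{L^2_v}^2\le E$, \eqref{eq:ent2} bounds the third term by $C\min(1,\sqrt E)(\sqrt E+E)\lesssim E$.

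Thus $\mathcal G\lesssim\sqrt{\mathcal G(D+E)}+E$, and $\mathcal G$ is finite a.e.
\end{proof}

\begin{lem}\label{lem:cross}
One has
\[
\Big|\int J\cdot\nabla(\xi\,x\cdot v)\Big|\lesssim D+\sqrt{DE},\qquad E\lesssim D+\int|v|^2\Gamma .
\]
\end{lem}
\begin{proof}
As $x\cdot v$ is a collision invariant, we may replace $\xi$ by $\xi-\iota$ in the first integral, for any constant $\iota$. Since $(x\cdot v)^2\lesssim k$, \eqref{eq:CS} bounds this integral by
\[
C\sqrt D\,\Big(\mathcal G+\int F(\xi-\iota)^2|A|\Big)^{1/2}.
\]
If $E\le1$, take $\iota=0$ and use \eqref{eq:ent1}. If $E>1$, take $\iota=1$ and note that $F\le f^+$ where $\xi\ne1$. In both cases $\int F(\xi-\iota)^2|A|\lesssim E$, and Lemma \ref{lem:garding} gives the first estimate.

For the second, \eqref{eq:ent1} gives $\int_{|v|>r}\Phi\lesssim r^{-2}\int|v|^2\Gamma$ for $0<r<\frac12$. So only the slow particles need attention. Choose $c_2>0$ such that $E\le c_2$ implies $\int_{B_1}|p|\le c_1$. If $E>c_2$, then $\int_{B_r}\Phi\lesssim r^3$ is at most $E/2$ for a fixed small $r$, and we are done.

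Suppose $E\le c_2$. On $B_1$ we have $A\ge c\,\mathrm{Id}$, and $F\ge c$ wherever $|u|<k$. Hence $\int_{B_1}|\nabla\xi|^2\lesssim\mathcal G\lesssim D+E$. Also $\Phi$ is comparable to $\xi^2$ on $B_1$: both are comparable to $u^2$ if $|u|<k$, and to $1$ otherwise. Poincar\'e's inequality yields
\[
\int_{B_r}\Phi\lesssim r^2\int_{B_{2r}}|\nabla\xi|^2+\int_{B_{2r}\setminus B_r}\xi^2\lesssim r^2(D+E)+\int_{|v|>r}\Phi .
\]
For a fixed small $r$, the term $r^2E$ is absorbed.
\end{proof}

\begin{prop}\label{prop:exp}
Regularized solutions satisfy \eqref{eq:decay}.
\end{prop}
\begin{proof}
Let $\Hh_\delta=\iint\big(\Phi-\delta(x\cdot v)\Gamma\big)$. By \eqref{eq:ent1}, $\frac12\Hh\le\Hh_\delta\le2\Hh$ for small $\delta>0$. Test \eqref{app} with $u-\delta\xi\,x\cdot v$. Since $\Phi$ and $\Gamma$ vanish on $\partial\Omega$, the transport term contributes $-\delta\iint|v|^2\Gamma$. The viscous term contributes
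\[
-\nu\iint\frac{|\nabla_xf|^2}F\Big(1-\delta\,\frac{x\cdot v}k\ind_{\{|u|<k\}}\Big)+\nu\delta\iint v\cdot\nabla_x\Gamma ,
\]
which is nonpositive for small $\delta$ because the last integral vanishes. By Lemma \ref{lem:cross},
\[
\frac{\mathrm d}{\mathrm dt}\Hh_\delta\le\int_\Omega\Big(-D-c\delta E+C\delta D+C\delta\sqrt{DE}\Big)\dd x\le-\frac{c\delta}2\Hh ,
\]
once $\delta$ is fixed small enough. Hence $\Hh(t)\le4e^{-\omega(t-t')}\Hh(t')$ for $t\ge t'\ge0$ and some $\omega>0$. We use this with $t'=0$ and $t'=1$, together with Proposition \ref{prop:univ}, and decrease $\omega$.
\end{proof}

\section{Gaussian tails and proof of the main theorem}\label{sec:gauss}

By Proposition \ref{prop:exp} and \eqref{eq:ent2}, $\int_{t_0}^\infty\iint\lv^2|p|\dd t\lesssim e^{-\omega t_0/2}$ for $t_0\ge1$. Theorem \ref{theo:eps} then provides $T_0$ and $\omega_1>0$, independent of $n$ and $\fin$, such that
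\begin{equation}\label{eq:poly}
|f-M|\le\min\big(\kappa_0,Ce^{-\omega_1t}\big)\lv^{-8}\qquad\text{for }t\ge T_0 .
\end{equation}
In particular $m\lesssim1$ and $f\le1-\kappa_0$ for $t\ge T_0$, by \eqref{eq:k0}.

\begin{prop}\label{prop:gauss}
$f\le Ce^{-c|v|^2}$ for $t\ge T_0+1$.
\end{prop}
\begin{proof}
Fix $t_1\ge T_0$ and let $\tau=t-t_1\in[0,1]$. With $\epsilon=\min(\frac16,\frac\beta4)$ and a large constant $L$, set
\[
\ell=L(1+\tau)+\tau^2x\cdot v-\epsilon\tau^3|v|^2,\qquad\bar f=h^{-1}(\ell),\qquad\bar F=\bar f(1-\bar f).
\]
For large $L$, we have $\bar f\ge1-\kappa_0\ge f$ at $\tau=0$, and $\bar f\ge M$ on $\overline\Omega\times\R^3$. Next,
\[
\frac{\T\bar f}{\bar F}=L+2\tau x\cdot v+(1-3\epsilon)\tau^2|v|^2\ge L-C+\tfrac14\tau^2|v|^2,
\]
and $\nu|\Delta_x\bar f|/\bar F\le\nu|v|^2\le1$ on $B_n$. Since $a(v-v_*)v\cdot v=a(v-v_*)v_*\cdot v_*$, \eqref{eq:poly} gives $Av\cdot v\lesssim\lv^\sigma$. Together with \eqref{eq:coef}, this yields
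\[
\frac{\dv(A\nabla\bar f-b\bar F)}{\bar F}=\dv A\cdot\nabla\ell+A:D^2\ell+(1-2\bar f)(A\nabla\ell-b)\cdot\nabla\ell-\dv b\le C+C\tau^2\lv^\sigma .
\]
Because $\sigma<2$, for large $L$ the function $\bar f$ is a supersolution of \eqref{app} with the coefficients $A,b$ frozen. The comparison principle of Appendix \ref{app:cauchy} gives $f\le\bar f\le e^\ell$. Take $\tau=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $T_\star=T_0+1$ and $\kappa_\star=\kappa_0$. The geometric mean of \eqref{eq:poly} and of the bound $|f-M|\lesssim e^{-c|v|^2}$ gives \eqref{eq:point} for regularized solutions, after decreasing $\omega$. They also satisfy \eqref{eq:decay}.

By Proposition \ref{prop:limit}, a subsequence converges almost everywhere, and weakly at each time, to a weak solution of \eqref{LFD}. The pointwise bounds pass to the limit, and so does \eqref{eq:decay} since $\Hh$ is convex and lower semicontinuous. The limit is smooth for $t>T_\star$ by Proposition \ref{prop:smooth}.
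\end{proof}

\appendix

\section{Regularity estimates}\label{app:reg}

We rely on the following linear theory. Let $\mathcal Q_r=(-r^2,0]\times B_{r^3}\times B_r$. Let $g$ be bounded, with $\nabla g\in L^2(\mathcal Q_1)$, and solve
\[
\T g=\dv(\mathsf A\nabla g)+\mathsf B\cdot\nabla g+\mathsf S\quad\text{in }\mathcal Q_1,
\]
where $\mathsf A$ is symmetric, $\Lambda^{-1}\le\mathsf A\le\Lambda$ and $|\mathsf B|\le\Lambda$.
\begin{itemize}
\item[(L1)] (\cite{GIMV}) There is $\vartheta=\vartheta(\Lambda)>0$ such that $\|g\|_{C^\vartheta(\mathcal Q_{1/2})}\le C(\Lambda)\big(\|g\|_{L^2(\mathcal Q_1)}+\|\mathsf S\|_{L^\infty(\mathcal Q_1)}\big)$.
\item[(L2)] (\cite{HS,IM}) Suppose also that $\mathsf A,\dv\mathsf A,\mathsf B$ have $C^\vartheta$ norms at most $\Lambda$, and $\mathsf S\in C^\vartheta$. Then, in $\mathcal Q_{1/2}$, the functions $\nabla g,D^2g,\T g$ are H\"older continuous with an exponent depending on $\vartheta$, and $g$ is $C^{2/3}$ in $x$. These norms are at most $C(\Lambda,\vartheta)\big(\|g\|_{L^\infty(\mathcal Q_1)}+\|\mathsf S\|_{C^\vartheta(\mathcal Q_1)}\big)$.
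\end{itemize}
The Schauder estimate (L2) is usually stated a priori. It applies to weak solutions because a cut-off multiple of $g$ is the unique energy solution of a linear Cauchy problem. It is therefore the $L^2$ limit of the smooth solutions obtained by mollifying the coefficients and the source, and these obey (L1) and (L2) where the cut-off equals one.

\begin{prop}\label{prop:smooth}
The limit $f$ given by Proposition \ref{prop:limit} belongs to $C^\infty((T_\star,\infty)\times\Omega\times\R^3)$.
\end{prop}
\begin{proof}
The argument is a bootstrap of the kind used in \cite{HS,GH}. For $t>T_\star$, \eqref{eq:Fisher} below and Lemma \ref{lem:ell} bound $\nabla f$ in $L^2_{\mathrm{loc}}$ uniformly in $n$. So the limit solves
\[
\mathcal Lf=-F\dv b,\qquad\mathcal Lg:=\T g-\dv(A\nabla g)+(1-2f)\,b\cdot\nabla g .
\]

\emph{Step 1: linear estimates.} We have $F\ge c$ on $B_1$ and $F\lesssim e^{-c|v|^2}$. In the formula for $Ae\cdot e$ used in Lemma \ref{lem:ell}, integrate over $B_1$ for a lower bound, and split at $|v-v_*|=\lv/4$ for an upper bound. This shows that $Ae\cdot e$ is comparable to $\lv^\gamma(|e|^2+|v\times e|^2)$. This quadratic form varies by a bounded factor on each unit ball.

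As in \cite{CSS}, a Galilean translation and a linear change of $(x,v)$ thus make $A$ uniformly elliptic near any point $(t_0,x_0,v_0)$, with a fixed $\Lambda$. After rescaling to a cylinder of radius $c\langle v_0\rangle^{-N}$, the other coefficients and the available H\"older norms are also bounded. Hence (L1) and (L2) hold with fixed exponents and with constants polynomial in $\langle v_0\rangle$.

Let $\X$ be the space of functions $g$ such that, for some $\vartheta>0$, $\lv^jg\in C^\vartheta(\mathcal C\times\R^3)$ for every $j$ and every compact $\mathcal C\subset(T_\star,\infty)\times\Omega$. Let $\X_i$ consist of the functions whose derivatives of order at most $i$ lie in $\X$. By (L1), $f\in\X$. The coefficients are convolutions of $f$ and $F$, so they are H\"older continuous with polynomial growth, and more generally they inherit the regularity of $f$. Then (L2) gives:
\begin{itemize}
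\item[($*$)] if $g,\mathcal Lg\in\X$ and $\nabla g\in L^2_{\mathrm{loc}}$, then $\nabla g,D^2g,\T g\in\X$, and $g$ is $C^{2/3}$ in $x$ with rapid decay in $v$.
\end{itemize}
This is uniform over families bounded in $\X$ with a common exponent.

\emph{Step 2: induction.} We prove that $f,\nabla f,D^2f\in\X_i$ for every $i$. The case $i=0$ is ($*$). Assume the claim for $i$, and let $g$ be a derivative of $f$ of order $i$. Then $\mathcal Lg$ is a sum of products of derivatives of $f$ of order at most $i$, possibly convolved, and of derivatives of $\nabla f,D^2f$ of order at most $i-1$. By ($*$), all derivatives of $f$ of order $i$ are $C^{2/3}$ in $x$.

By interpolation, the quotients $g_\eta=|\eta|^{-1/2}\big(g(t,x+\eta,v)-g(t,x,v)\big)$ and their images $\mathcal Lg_\eta$ are bounded in $\X$ for small $\eta$. Applying ($*$) to $g_\eta$ shows that the second differences of $g$ in $x$ are $O(|\eta|^{7/6})$, with rapid decay in $v$. Hence $\nabla_xg\in\X$, and $\partial_tg=\T g-v\cdot\nabla_xg\in\X$. So $f\in\X_{i+1}$.

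The ordinary difference quotients of $g$ in $t$, $x$, $v$, and their images under $\mathcal L$, are now bounded in $\X$. A last application of ($*$) gives $\nabla f,D^2f\in\X_{i+1}$.
\end{proof}

\section{The Cauchy problem}\label{app:cauchy}

\subsection{The regularized problem}
Let $0\le g\le1$ be measurable on $(0,1)\times\mathcal O_n$, extended by $M$. The coefficients $\mathsf A=A[g(1-g)]$, $\mathsf b=b[g]$ and $\dv\mathsf b$ are bounded on $(0,1)\times\mathcal O_n$, uniformly in $g$. Moreover $\mathsf A\ge c_n\mathrm{Id}$ there, thanks to the velocities $|v_*|>n$. The problem
\[
\T f-\nu\Delta_xf=\dv\big(\mathsf A\nabla f-\mathsf b\,(f(1-f))_+\big),\qquad f-M\in L^2\big(0,1;H^1_0(\mathcal O_n)\big),
\]
with the datum of \eqref{app}, is uniformly parabolic with a Lipschitz nonlinearity. It has a unique solution.

It also obeys a comparison principle. Let $\bar f$ be a smooth supersolution which lies above $f$ initially and above $M$ on $\partial\mathcal O_n$. Testing the difference of the equations with $(f-\bar f)_+$ and using Gronwall's lemma gives $f\le\bar f$. The same holds for subsolutions. Comparison with $\kappa e^{-Kt}$ and $1-\kappa e^{-Kt}$, where $K\ge\|\dv\mathsf b\|_\infty$ and $\kappa$ is small, keeps $f$ away from $0$ and $1$.

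The map $g\mapsto f$ is compact in $L^2$ by the Aubin--Lions lemma. It is continuous because $\mathsf A$ and $\mathsf b$ are uniformly bounded and depend continuously on $g$ in $L^2$. Schauder's theorem gives a solution of \eqref{app} on $[0,1]$, and we repeat the construction on successive unit intervals.

\subsection{Compactness in velocity}
Let $f^n$ be the regularized solutions. From now on, constants may depend on $\fin$. By \eqref{eq:H} and \eqref{eq:ent2}, the quantities $\sup_t\iint\lv^2f^n$, $\int_0^\infty\int_\Omega D$ and $\nu\|\nabla_xf^n\|_{L^2}^2$ are bounded. Expanding the square in $D$ and integrating by parts,
\begin{equation}\label{eq:Fisher}
\mathcal I:=\int\frac{A\nabla f\cdot\nabla f}F\dd v=D-\int f\dv b\dd v\lesssim D+m^2 .
\end{equation}
Since the equation contains $f(1-f)$, we need strong convergence, including where $A$ degenerates because $f$ is close to $0$ or $1$. This is the obstruction met in \cite{Sampaio}. The next lemma removes it: as in the Modica--Mortola inequality, $\mathcal I$ controls the square of a perimeter.

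\begin{lem}\label{lem:vcomp}
For all $R\ge1$ and $\epsilon\in(0,1)$ there are $r_0,C>0$, depending only on $R,\epsilon,\gamma$, such that at almost every $(t,x)$,
\[
\|f-f*\rho_r\|_{L^1(B_R)}\le\epsilon+Cr\sqrt{\mathcal I}\qquad\text{for }r<r_0 .
\]
\end{lem}
\begin{proof}
In this proof constants depend on $R$ and $\epsilon$. Write $\Pi=\Pi(v-v_*)$. By symmetry and the arithmetic--geometric mean inequality,
\begin{equation}\label{eq:MM}
\mathcal I=\int\!\!\int|v-v_*|^{\gamma+2}\,\frac{F_*}F\,|\Pi\nabla f|^2\dd v\dd v_*\ge\int\!\!\int|v-v_*|^{\gamma+2}\,|\Pi\nabla f|\,|\Pi\nabla f_*|\dd v\dd v_* .
\end{equation}
Cover $B_R$ by a grid of cubes of small side $l$. Call a cube bad if the integral of $|\nabla f|$ over the concentric double cube exceeds $\Lambda\sqrt{\mathcal I}$. For $r<l/2$, the other cubes contribute at most $C\Lambda r\sqrt{\mathcal I}$. It suffices to show that the bad cubes have total measure at most $\epsilon$, for suitable $l$ and $\Lambda$.

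Suppose not. Fix a small $\varrho=\varrho(R,\epsilon)$ and take $l\ll\varrho$. We can choose successively four bad cubes, each with centre at distance at least $\varrho$ from the previous centres and from the lines joining them. Any three of the centres form a triangle of area at least $\varrho^2/2$. Let $C_1,\dots,C_4$ be the double cubes. If $l$ is small, then for distinct $i,j,j'$, all $v\in C_i$, $v'\in C_j$, $v''\in C_{j'}$ and all $e\in\R^3$,
\[
|\Pi(v-v')e|+|\Pi(v-v'')e|\ge2c|e| .
\]
Set $P_{ij}=\int_{C_i}\min_{v'\in C_j}|\Pi(v-v')\nabla f(v)|\dd v$. Then $P_{ij}+P_{ij'}>2c\Lambda\sqrt{\mathcal I}$. So for each $i$, at most one index $j$ has $P_{ij}\le c\Lambda\sqrt{\mathcal I}$. This rules out at most four of the six pairs $\{i,j\}$. For a remaining pair, \eqref{eq:MM} gives
\[
\mathcal I\ge c'P_{ij}P_{ji}>c'c^2\Lambda^2\,\mathcal I ,
\]
which is impossible for large $\Lambda$.
\end{proof}

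\subsection{Passage to the limit}
\begin{prop}\label{prop:limit}
A subsequence of $(f^n)$ converges almost everywhere, and weakly at each time, to a weak solution of \eqref{LFD}.
\end{prop}
\begin{proof}
\emph{Strong convergence.} Let $\chi\in C_c^\infty((0,\infty)\times\Omega)$ with $0\le\chi\le1$, and let $n>R$. For $|v|<R$, the function $z=\chi f^n$ solves
\[
(\T-\nu\Delta_x)z=D^2:(Az)-\dv\big(\chi(f^n\dv A+bF)\big)+f^n(\T\chi-\nu\Delta_x\chi)-2\nu\nabla_x\chi\cdot\nabla_xf^n .
\]
By \eqref{eq:coef}, Lemma \ref{lem:avg} applies with $\mathcal E$ independent of $n$. For fixed $j_0$, the equation bounds $P_{j_0}\bar z$ in $W^{1,1}(\R\times\R^3)$. So \eqref{eq:avg1} shows that the velocity averages of $f^n$ are relatively compact in $L^1_{\mathrm{loc}}$, and so is $f^n*\rho_r$ for each $r$.

By \eqref{eq:Fisher}, $\sqrt{\mathcal I}$ is bounded in $L^1_{\mathrm{loc}}$. Lemma \ref{lem:vcomp} then shows that $f^n$ is relatively compact in $L^1_{\mathrm{loc}}$. Along a subsequence, $f^n\to f$ a.e. Since the energy is bounded and $\sigma<2$, also $\lv^\sigma f^n\to\lv^\sigma f$ in $L^1((0,T)\times\Omega\times\R^3)$ for every $T$.

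The coefficients therefore converge in $L^1_{\mathrm{loc}}$, and condition (1) of Definition \ref{def:weak} passes to the limit. For $\psi\in C_c^\infty(\Omega\times\R^3)$, the functions $t\mapsto\iint f^n\psi$ are uniformly Lipschitz. This gives weak convergence at each time and the weak continuity of $f$.

\smallskip
\emph{The boundary condition.} Let $\varphi$ be as in condition (2), and let $\varrho(x)$ be the signed distance to $\partial\Omega$, positive in $\Omega$. For small $\delta$ we have $v\cdot\nabla_x\varrho\ge c>0$ on $\operatorname{supp}\varphi\cap\{0<\varrho<2\delta\}$. Let $\chi_0\ge0$ be smooth and nonincreasing, with $\chi_0'<0$ on $[0,1]$ and $\chi_0=0$ on $[2,\infty)$. Test \eqref{eq:kato} with $\varphi\,\chi_0(\varrho/\delta)$ and discard $\mu$. With constants depending on $\varphi$,
\[
\frac1\delta\int\!\!\iint\ind_{\{\varrho<\delta\}}\,\zeta\varphi\dd t\lesssim\nu\delta^{-2}+\sup_t\int_{\{0<\varrho<2\delta\}}m\dd x .
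\]
For every $R\ge1$, Pauli's bound gives $m\lesssim R^5+R^{\sigma-2}\int\lv^2f^n\dd v$. So the last term is $\lesssim R^5\delta+R^{\sigma-2}$, uniformly in $n$. Recall that $|p|\le\zeta+s+d$. Letting successively $n\to\infty$, $\delta\to0$, $R\to\infty$ and $s,d\to0$, we obtain condition (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDL}
\textsc{R. Alonso, V. Bagland, L. Desvillettes \& B. Lods}, About the Landau-Fermi-Dirac equation with moderately soft potentials, \textit{Arch. Ration. Mech. Anal.} \textbf{244} (2022), 779--875; arXiv:2104.09170.

\bibitem{ABL}
\textsc{R. Alonso, V. Bagland \& B. Lods}, Long time dynamics for the Landau-Fermi-Dirac equation with hard potentials, \textit{J. Differential Equations} \textbf{270} (2021), 596--663.

\bibitem{bag}
\textsc{V. Bagland}, Well-posedness for the spatially homogeneous Landau-Fermi-Dirac equation for hard potentials, \textit{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{134} (2004), 415--447.

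\bibitem{BLN}
\textsc{C. Bardos, A.-Y. le Roux \& J.-C. N\'ed\'elec}, First order quasilinear equations with boundary conditions, \textit{Comm. Partial Differential Equations} \textbf{4} (1979), 1017--1034.

\bibitem{BCG}
\textsc{J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol \& J. Yang}, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.

\bibitem{CSS}
\textsc{S. Cameron, L. Silvestre \& S. Snelson}, Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials, \textit{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{35} (2018), 625--642.

\bibitem{CM}
\textsc{K. Carrapatoso \& S. Mischler}, The Landau equation in a domain, arXiv:2407.09031.

\bibitem{DD}
\textsc{D. Deng \& R. Duan}, Spectral gap formation to kinetic equations with soft potentials in bounded domain, arXiv:2105.00901.

\bibitem{DV}
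\textsc{L. Desvillettes \& C. Villani}, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, \textit{Invent. Math.} \textbf{159} (2005), 245--316.

\bibitem{GGZ}
\textsc{W. Golding, M. P. Gualdani \& N. Zamponi}, Existence of smooth solutions to the Landau-Fermi-Dirac equation with Coulomb potential, arXiv:2107.10463.

\bibitem{GH}
\textsc{W. Golding \& C. Henderson}, Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation, arXiv:2608.31071.

\bibitem{GIMV}
\textsc{F. Golse, C. Imbert, C. Mouhot \& A. F. Vasseur}, Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation, \textit{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} \textbf{19} (2019), 253--295.

\bibitem{HS}
\textsc{C. Henderson \& S. Snelson}, $C^\infty$ smoothing for weak solutions of the inhomogeneous Landau equation, \textit{Arch. Ration. Mech. Anal.} \textbf{236} (2020), 113--143.

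\bibitem{IM}
\textsc{C. Imbert \& C. Mouhot}, The Schauder estimate in kinetic theory with application to a toy nonlinear model, \textit{Ann. H. Lebesgue} \textbf{4} (2021), 369--405.

\bibitem{Leray}
\textsc{J. Leray}, Sur le mouvement d'un liquide visqueux emplissant l'espace, \textit{Acta Math.} \textbf{63} (1934), 193--248.

\bibitem{LPT}
\textsc{P.-L. Lions, B. Perthame \& E. Tadmor}, A kinetic formulation of multidimensional scalar conservation laws and related equations, \textit{J. Amer. Math. Soc.} \textbf{7} (1994), 169--191.

\bibitem{Sampaio}
\textsc{P. Sampaio}, Global solutions to the Landau-Fermi-Dirac equation, arXiv:2410.12681.

\end{thebibliography}
\end{document}
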